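\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\St}{\operatorname{St}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Newforms and twisted Jacquet modules for $\GL_m(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a theory of newforms for $\GL_m(D)$, where $D$ is any central division algebra over a non-archimedean local field. For a generic irreducible representation, we compute the level from the epsilon factor, show that the space of newforms maps isomorphically onto the twisted Jacquet module, and count the oldforms. We then determine the level and the dimension of the space of newforms of every irreducible representation, and make both explicit for Speh representations.
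\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field. Every generic irreducible representation of $\GL_m(F)$ contains a canonical line, the line of newforms of Casselman \cite{Cas73} and of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS81} (see also \cite{Jac12,Mat13}). Its level is the conductor of the epsilon factor, and the Whittaker functional does not vanish on it. Reeder \cite{Ree91} counted the oldforms, and Atobe, Kondo and Yasuda \cite{AKY22} extended the theory to non-generic representations. These proofs depend on the uniqueness of Whittaker models, which fails for the inner forms $\GL_m(D)$. Prasad and Raghuram \cite{PR00} began a theory of newforms for $\GL_2(D)$, and found the level and the space of newforms for principal series and for a family of supercuspidal representations. We know of no general result for $D\neq F$, even when $m=2$. This note treats all $m$ and all $D$, with no restriction on $F$.

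Let $d$ be the index of $D$, and let $\oo\supset\pp$ be its maximal order and maximal ideal. For $c\geq0$, let $K(c)$ be the group of matrices in $\GL_m(\oo)$ whose last row is congruent to $(0,\dots,0,1)$ modulo $\pp^c$. Let $U$ be the upper unitriangular subgroup, and let $\theta$ be the non-degenerate character of $U$ of conductor $\oo$ fixed in \S\ref{notation}. A smooth complex representation $\pi$ is \emph{generic} if its twisted Jacquet module $\pi_{U,\theta}$ is non-zero. The stabiliser of $\theta$ in the diagonal subgroup is a copy of $D^\times$, and it normalises $K(c)$. For irreducible $\pi$, put
\[c(\pi)=f(\pi)-m(d-1),\]
where $f(\pi)$ is the conductor exponent of the Godement--Jacquet epsilon factor, that is, the Artin conductor of the Langlands parameter of $\pi$. Our first result is the following (see \S\ref{generic}).

\begin{theorem}\label{thmA}
Let $\pi$ be a generic irreducible representation of $\GL_m(D)$. Then $\pi^{K(c)}=0$ for $c<c(\pi)$, and the natural map
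\[\pi^{K(c(\pi))}\longrightarrow\pi_{U,\theta}\]
is an isomorphism of $D^\times$-representations. For every $i\geq0$,
\[\dim\pi^{K(c(\pi)+i)}=\binom{i+m-1}{m-1}\dim\pi_{U,\theta}.\]
\end{theorem}

Theorem \ref{thmA} has the same shape as a result of Nadimpalli and Sheth \cite{NS23}. They realised the twisted Jacquet modules of depth-zero principal series of $\GL_2(D)$, and of their subquotients, as spaces of semi-invariants of the pro-$p$ Iwahori subgroup. In place of multiplicity one, they prove that a natural map from a compact model to the twisted Jacquet module is bijective. We do the same at every depth and in every rank, with the groups $K(c)$. To find the right level we use the Godement--Jacquet functional equation, which remains a scalar identity over $D$. For $D=F$, this equation was applied to newforms in \cite{KY12,Hum21}, and to lower bounds for the level in \cite{AKY22}. The additional point here is that its top coefficient detects whether a vector is old (Lemma \ref{level}). This produces newforms without any Rankin--Selberg theory.

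For non-generic representations we use the groups of \cite{AKY22}. Given a partition $\lambda$ with at most $m$ parts, let $K(\lambda)\subseteq\GL_m(\oo)$ consist of the matrices whose $i$-th row from the bottom is congruent to that of the identity modulo $\pp^{\lambda_i}$, for all $i$. Write $\mu<\lambda$ if $\mu_i<\lambda_i$ at the last index where they differ. Let $\lambda(\pi)$ be the smallest $\lambda$ with $\pi^{K(\lambda)}\neq0$.

\begin{theorem}\label{thmB}
Let $\pi$ be any irreducible representation of $\GL_m(D)$. Then $\pi^{K(\mu)}=0$ whenever $|\mu|<c(\pi)$, and $|\lambda(\pi)|=c(\pi)$. The partition $\lambda(\pi)$ and the dimension of $\pi^{K(\lambda(\pi))}$ are given by Bernstein--Zelevinsky derivatives, as in Theorem \ref{general}.
\end{theorem}

In both theorems, the dimension count for the Iwahori-spherical factor of $\pi$ is transported from the split case, where we quote \cite{Ree91,AKY22}. The other factor is treated directly. In the last section we compare germ expansions under the Jacquet--Langlands correspondence, as in \cite{Pra00,Cai23,NS23}, to compute the level of Speh representations and to exhibit a family of them with a unique line of newforms (see Corollary \ref{speh}).

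\section{Preliminaries}

We collect the notation and the results that will be quoted.

\subsection{}\label{notation}
Let $q_F$ be the cardinality of the residue field of $F$, let $q=q_F^d=|\oo/\pp|$, and let $\varpi$ be a uniformizer of $D$. Put $G_m=\GL_m(D)$ and $K_m=\GL_m(\oo)$, with $G_0$ trivial. For $g\in G_m$, let $\val g$ be the valuation of its reduced norm, and put $|g|=q^{-\val g}$. If $g$ is integral, $\val g$ is the length of $\oo^m/g\oo^m$. Normalised parabolic induction is denoted by $\times$.

Fix a character $\psi_F$ of $F$ which is trivial on $\pp_F$ but not on $\oo_F$. Let $\psi$ be its composition with the reduced trace of $D$, or of $M_m(D)$. On $D$ it is trivial on $\pp$ but not on $\oo$. For upper unitriangular $u$ put $\theta(u)=\psi(\varpi\sum_i u_{i,i+1})$. The stabiliser of $\theta$ in the diagonal subgroup consists of the matrices $\diag(\varpi^{1-m}a\varpi^{m-1},\dots,\varpi^{-1}a\varpi,a)$ with $a\in D^\times$.

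\subsection{}\label{modules}
We regard $\oo^m$ as a right module of columns. A finite $\oo$-module is isomorphic to $M_\lambda=\bigoplus_i\oo/\pp^{\lambda_i}$ for a unique partition $\lambda$, its type. Its submodules and quotients have types $\mu\subseteq\lambda$.

Let $M$ be a finitely generated module. A surjection $\phi:\oo^m\to M$ is the sum of a projective cover and a zero map, so $K_m$ acts transitively on such surjections. Let $K_\phi$ be the stabiliser of $\phi$. For a smooth representation $\pi$ of $G_m$, put $\pi(M)=\pi^{K_\phi}$, and put $\pi(M)=0$ if there is no surjection. This is exact in $\pi$, and $\pi(M_\lambda)\simeq\pi^{K(\lambda)}$. As in \cite{AKY22},
\begin{equation}\label{mackey}
(\pi_1\times\pi_2)(M)\simeq\bigoplus_{M_1\subseteq M}\pi_1(M_1)\otimes\pi_2(M/M_1)\qquad(M\text{ finite}).
\end{equation}
Indeed, the integral points of the parabolic subgroup act on the surjections $\phi$, and the orbits are classified by $M_1=\phi(\oo^{m_1})$. The stabiliser of $\phi$ projects onto the product of the stabilisers of $\oo^{m_1}\to M_1$ and $\oo^{m_2}\to M/M_1$. Both facts follow by lifting maps $\oo^{m_2}\to M_1$ to $\oo^{m_1}$.

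For finite sequences of non-negative integers, padded with zeros, write $a\preceq b$ if $\sum_{i>j}a_i\leq\sum_{i>j}b_i$ for all $j\geq0$. This implies $a\leq b$ for the total order of the introduction. Let $g^\lambda_{\mu\nu}$ be the number of submodules of $M_\lambda$ of type $\mu$ with quotient of type $\nu$. By \cite[II.4]{Mac95}, it depends on $\oo$ only through $q$, and
\begin{equation}\label{hall}
g^\lambda_{\mu\nu}\neq0\ \Longrightarrow\ \mu+\nu\preceq\lambda,\qquad g^{\mu+\nu}_{\mu\nu}=1.
\end{equation}
The commutativity of $\oo$ plays no role here: the Hall algebra is generated by the semisimple modules, and multiplying by one of them amounts to counting subspaces over $\oo/\pp$ in a given position relative to a flag.

\subsection{}\label{derivatives}
Let $P\subset G_m$ be the group of matrices with last row $(0,\dots,0,1)$. For $1\leq k\leq m$, let $R_k\subseteq P$ consist of the matrices $\left(\begin{smallmatrix}a&b\\0&u\end{smallmatrix}\right)$ with $a\in G_{m-k}$ and $u$ upper unitriangular of size $k$. We extend $\theta$ to $R_k$ through $u$. The $k$-th \emph{derivative} $\pi^{(k)}$ is the space of $\theta$-coinvariants of the subgroup $\{a=1\}$. It is a representation of $G_{m-k}$, which we do not normalise. It is exact in $\pi$, and $\pi^{(m)}=\pi_{U,\theta}$. For $\pi$ of finite length, $\dim\pi_{U,\theta}$ is finite and is multiplicative under parabolic induction \cite[Theorems 1.5, 1.6]{HV23}. Hence derivatives preserve finite length.

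For a representation $\sigma$ of $G_{m-k}$, let $I_k(\sigma)$ be the unnormalised compact induction of $\sigma\otimes\theta$ from $R_k$ to $P$. For $v\in\pi$ and $p\in P$, let $W^k_v(p)$ be the image of $\pi(p)v$ in $\pi^{(k)}$. Every smooth representation $\pi$ of $P$ has a filtration $\pi=\pi_1\supseteq\dots\supseteq\pi_{m+1}=0$ such that $v\mapsto W^k_v$ induces an isomorphism
\begin{equation}\label{bz}
\pi_k/\pi_{k+1}\xrightarrow{\ \sim\ }I_k(\pi^{(k)}).
\end{equation}
This is \cite[3.2, 3.5]{BZ77}. The proof only uses the fact that $G_{m-1}$ is transitive on the non-trivial characters of $D^{m-1}$, with a mirabolic subgroup as stabiliser. In particular, $v$ is determined by the functions $W^k_v$.

\subsection{}\label{factors}
Let $\pi$ be irreducible, $v\in\pi$ and $\Phi\in C_c^\infty(M_m(D))$. Consider the formal Laurent series
\[\zeta(\Phi,v;z)=\int_{G_m}\Phi(g)z^{\val g}\pi(g)v\,dg,\qquad
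\check\zeta(\Phi,v;z)=\int_{G_m}\Phi(g)z^{\val g}\pi(g^{-1})v\,dg.\]
Let $Q_\pi$ and $\check Q_\pi$ be the inverses of the $L$-factors of $\pi$ and $\pi^\vee$, written in the variable $z=q_F^{-s-(md-1)/2}$. They are polynomials with constant term $1$. By \cite[Theorem 3.3]{GJ72}, $Q_\pi\zeta$ and $\check Q_\pi\check\zeta$ are Laurent polynomials, and
\begin{equation}\label{fe}
\bigl(\check Q_\pi\,\check\zeta(\widehat\Phi,v)\bigr)(q^{-m}z^{-1})=\epsilon\,z^{c(\pi)-m}\,\bigl(Q_\pi\,\zeta(\Phi,v)\bigr)(z)
\end{equation}
for a constant $\epsilon\neq0$. Here $\widehat\Phi$ is the Fourier transform for $\psi$. The exponent is $f(\pi)-md$ because $\psi_F$ has conductor $\pp_F$. Up to a sign, the local factors are those of the Langlands parameter \cite[\S2]{ABPS16}.

Call a representation of finite length \emph{purely ramified} if no unramified character of $D^\times$ occurs in the cuspidal support of any of its subquotients. If $\pi$ is irreducible and purely ramified, its parameter has no inertia invariants. So $Q_\pi=1$ and $c(\pi)\geq m$, and $c(\pi)$ is the sum of the $c(\rho)$ over the cuspidal support. In particular, $c$ is constant on the Bernstein component of $\pi$. The derivatives of $\pi$ are purely ramified, and their irreducible subquotients $\sigma$ satisfy $c(\sigma)<c(\pi)$.

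Every irreducible $\pi$ factors as $\pi_r\times\pi_u$, where $\pi_r$ is purely ramified and $\pi_u$ is Iwahori-spherical \cite{Tad90,MS14}. We have $c(\pi)=c(\pi_r)+c(\pi_u)$.

\section{Newforms in the purely ramified case}

We first keep track of how the conductor drops under successive derivatives. For a sequence $a$ of positive integers and a purely ramified $\pi$, define $w_a(\pi)$ as follows. It is additive in $\pi$. For the trivial representation of $G_0$, it is $1$ if $a$ is empty and $0$ otherwise. For irreducible $\pi$ with $m\geq1$, it is $0$ unless $|a|=c(\pi)$, and in that case, writing $a=(a_1,a')$,
\[w_a(\pi)=\sum_{k=1}^m w_{a'}(\pi^{(k)}).\]
Thus $w_a(\pi)$ is the dimension of the part of the degenerate Whittaker spaces of $\pi$ on which the successive blocks carry the conductors $a_1,a_2,\dots$. We call $a$ a \emph{profile} of $\pi$ if $w_a(\pi)\neq0$. By \eqref{bz}, every irreducible purely ramified representation has a profile.

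\begin{theorem}\label{ramified}
Let $\pi$ be irreducible and purely ramified.
\begin{enumerate}
\item If $\pi(M_\mu)\neq0$, then $a\preceq\mu$ for some profile $a$ of $\pi$.
\item Let $\lambda$ be a profile of $\pi$ which is minimal for $\preceq$. Then $\lambda$ is a partition, and $\dim\pi(M_\lambda)=w_\lambda(\pi)$.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. They do not assume that $\pi$ is purely ramified.

\subsection{The level of a vector}
Let $\phi:\oo^m\to M$ be a surjection, and let $L\subseteq\oo^m$ be a lattice with $\phi(L)=M$. By transitivity, $L=g_L\oo^m$ for some $g_L$ with $\phi g_L=\phi$, and the coset $g_LK_\phi$ is unique. For $v\in\pi^{K_\phi}$ put
\[T_jv=\sum_L\pi(g_L)v,\qquad Z(v)=\sum_{j\geq0}z^j\,T_jv,\]
where $L$ runs over such lattices of colength $j$. The $T_j$ preserve $\pi^{K_\phi}$, and $T_0=1$. For a submodule $S\subseteq M$, let $\phi_S$ be the induced surjection onto $M/S$.

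\begin{lemma}\label{level}
Let $\pi$ be irreducible, let $M$ have finite length $\ell$, and let $0\neq v\in\pi^{K_\phi}$. Then $Q_\pi Z(v)$ is a non-zero polynomial of degree at most $\ell-c(\pi)$. In particular $\ell\geq c(\pi)$. If the degree is less than $\ell-c(\pi)$, then
\[v\in\sum_S\pi^{K_{\phi_S}},\]
where $S$ runs over the simple submodules of $M$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ reduces the $i$-th coordinate modulo $\pp^{l_i}$, where $l_i\geq0$ and $\sum l_i=\ell$. Put $\delta=\diag(\varpi^{l_1-1},\dots,\varpi^{l_m-1})$, and let $\Phi$ be the characteristic function of $\{g\in M_m(\oo):\phi g=\phi\}$. Then $\zeta(\Phi,v)$ is a positive multiple of $Z(v)$. The function $\widehat\Phi$ is a positive multiple of $\psi$ on $M_m(\oo)\delta^{-1}$ and vanishes elsewhere. On this set $\val\geq m-\ell$, with equality exactly on $K_m\delta^{-1}$. So $\check\zeta(\widehat\Phi,v)$ has no terms of degree less than $m-\ell$, and its coefficient in that degree is a positive multiple of $\pi(\delta)e$, where
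\[e=\int_{K_m}\psi(\delta^{-1}\kappa)\,\pi(\kappa^{-1})v\,d\kappa.\]
By \eqref{fe}, $Q_\pi Z(v)$ has degree at most $\ell-c(\pi)$, and its coefficient in that degree is a non-zero multiple of $\pi(\delta)e$. Its constant term is $v$. This proves the first two assertions.

Now suppose that $e=0$. On the finite abelian group $X=\Hom(\oo^m,M)=M^m$, define $\xi(\phi\kappa)=\pi(\kappa^{-1})v$ for $\kappa\in K_m$, and put $\xi=0$ on the non-surjective maps. For a character $\chi$ of $X$, put $\widehat\xi(\chi)=\sum_x\chi(x)\xi(x)$. Then
\begin{equation}\label{equiv}
\widehat\xi\bigl(\chi(\,\cdot\,\kappa)\bigr)=\pi(\kappa)\widehat\xi(\chi)\qquad(\kappa\in K_m).
\end{equation}
Let $S(\chi)$ be the largest submodule $S\subseteq M$ such that $\chi$ is trivial on $S^m$. It is constant on $K_m$-orbits. Fourier inversion gives $v=\xi(\phi)=\sum_Sv_S$, where
\[v_S=|X|^{-1}\sum_{S(\chi)=S}\chi(\phi)^{-1}\widehat\xi(\chi).\]
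By \eqref{equiv}, $v_S$ is fixed by $K_{\phi_S}$. Every non-zero $S$ contains a simple submodule, so it remains to show that $v_0=0$.

The characters with $S(\chi)=0$ are the $m$-tuples which generate the Pontryagin dual of $M$ as a left $\oo$-module. They form a single $K_m$-orbit, as in \S\ref{modules}. This orbit contains the character $\chi_1$ given by $\chi_1(\phi x)=\psi(\delta^{-1}x)$ for $x\in M_m(\oo)$, and $\widehat\xi(\chi_1)$ is a multiple of $e$. Hence $\widehat\xi$ vanishes on the whole orbit by \eqref{equiv}, and $v_0=0$.
\end{proof}

\subsection{Restriction to the mirabolic subgroup}
Fix a partition $\lambda'$ with fewer than $m$ parts, and put $M'=M_{\lambda'}$. Let $\phi':\oo^m\to M'$ reduce the $i$-th coordinate modulo $\pp^{\lambda_i'}$ for each $i$. For $0\leq c\leq\infty$, with $\pp^\infty=0$, define
\[\phi_c:\oo^m\to M'\oplus\oo/\pp^c,\qquad x\mapsto(\phi'(x),x_m\bmod\pp^c),\]
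and put $J_c=K_{\phi_c}$. Then $J_\infty$ is a compact open subgroup of $P$, and $\pi^{J_\infty}$ is the union of the $\pi^{J_c}$ for finite $c$. By Nakayama's lemma, the lattices on which $\phi_c$ is surjective are the same for all $c\geq1$. So for $c\geq1$ the operator $T_j$ on $\pi^{J_c}$ is the restriction of $T_j$ on $\pi^{J_\infty}$.

For $1\leq k\leq m$ and $\nu\in\mathbb Z^{k-1}$, put $t_\nu=\diag(1_{m-k},\varpi^{\nu_1},\dots,\varpi^{\nu_{k-1}},1)$. View $D^{m-k}$ as the span of the first $m-k$ coordinate vectors. For $p\in P$ put
\[M(p)=\phi'\bigl(p^{-1}D^{m-k}\cap\oo^m\bigr)\subseteq M'.\]

\begin{lemma}\label{support}
Let $v\in\pi^{J_\infty}$. If $W^k_v(p)\neq0$, then $\pi^{(k)}(M(p))\neq0$. If $M(p)=M'$, then $p\in R_kt_\nu J_\infty$ for a unique $\nu$.
\end{lemma}

\begin{proof}
By the Iwasawa decomposition, $p=rt_\nu\kappa$ with $r\in R_k$, $\kappa\in P\cap K_m$ and a unique $\nu$. The restriction $\varphi$ of $\phi'\kappa^{-1}$ to $\oo^{m-k}$ has image $M(p)$. The group $K_\varphi\subseteq K_{m-k}$ commutes with $t_\nu$ and lies in $\kappa J_\infty\kappa^{-1}$. Hence it fixes $W^k_v(t_\nu\kappa)$, which proves the first assertion.

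If $M(p)=M'$, then $\lambda'$ has at most $m-k$ parts. By transitivity and lifting, there is $r_0=\left(\begin{smallmatrix}a&b\\0&1_k\end{smallmatrix}\right)\in K_m$ with $\phi'\kappa^{-1}r_0=\phi'$. Then $\kappa\in r_0J_\infty$ and $t_\nu r_0\in R_kt_\nu$.
\end{proof}

Put $f^k_v(\nu)=W^k_v(t_\nu)$. The next lemma is a form of Shintani's recursion \cite{Shi76}. Its hypotheses hold trivially when $k=m$ and $M'=0$.

\begin{lemma}\label{recursion}
Suppose that $\pi^{(k)}(M_\mu)=0$ for all $\mu\subsetneq\lambda'$, and that $T_j=0$ on $\pi^{(k)}(M')$ for all $j>0$. Let $v\in\pi^{J_\infty}$.
\begin{enumerate}
\item The function $f^k_v$ determines $W^k_v$. It is supported on partitions and has values in $\pi^{(k)}(M')$. Every finitely supported function with these properties comes from $I_k(\pi^{(k)})^{J_\infty}$.
\item For a partition $\nu$ with at most $k-1$ parts,
\[f^k_{T_jv}(\nu)=\sum_\mu\gamma_{\nu\mu}f^k_v(\mu),\qquad\gamma_{\nu\mu}>0,\]
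where $\mu\in\mathbb Z^{k-1}$ satisfies $|\mu|=|\nu|+j$ and $\mu_1\geq\nu_1\geq\mu_2\geq\nu_2\geq\cdots\geq\mu_{k-1}\geq\nu_{k-1}$.
\item Let $\mu$ lie in the support of $f^k_v$, with $\mu_1$ maximal among the elements of the support of the same size. Then $f^k_{T_{\mu_1}v}(\mu_2,\mu_3,\dots)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda'$ has more than $m-k$ parts, then $\pi^{(k)}(M')=0$, and $W^k_v=0$ by Lemma \ref{support}. So assume that it has at most $m-k$ parts, and regard $\phi'$ also as a map on $\oo^{m-k}$. Put $\nu_k=\mu_k=0$.

(1) By Lemma \ref{support}, $W^k_v$ is supported on the double cosets $R_kt_\nu J_\infty$. The group $R_k\cap t_\nu J_\infty t_\nu^{-1}$ acts on $\pi^{(k)}\otimes\theta$ through the stabiliser of $\phi'$ in $K_{m-k}$, and through $\theta$ on the matrices $u$ with $u_{i,i+1}\in\pp^{\nu_i-\nu_{i+1}}$. The latter character is trivial exactly when $\nu$ is a partition.

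(2) We have $f^k_{T_jv}(\nu)=\sum_LW^k_v(t_\nu g_L)$. Put $L''=L\cap D^{m-k}$. Since $\phi'g_L=\phi'$, we have $M(t_\nu g_L)=\phi'(L'')$. By Lemma \ref{support}, only the lattices with $\phi'(L'')=M'$ contribute. For these we take $g_L=\left(\begin{smallmatrix}a&b\\0&u\end{smallmatrix}\right)$ in Hermite form, as follows.
\begin{itemize}
\item The matrix $a$ satisfies $a\oo^{m-k}=L''$ and $\phi'a=\phi'$.
\item The matrix $u$ is upper triangular, with diagonal entries $\varpi^{\mu_i-\nu_i}$ for some $\mu_i\geq\nu_i$. Its other entries in the $i$-th row run over $\oo/\pp^{\mu_i-\nu_i}$.
\item The columns of $b$ run over $\ker\phi'/(\ker\phi'\cap L'')\simeq\oo^{m-k}/L''$.
\end{itemize}
Then $W^k_v(t_\nu g_L)=\theta(t_\nu g_Lt_\mu^{-1})\,\pi^{(k)}(a)f^k_v(\mu)$, and the first factor depends only on $u$. Summing over $b$, and over the $a$ with $\val a=i$, applies $q^{ki}T_i$ to $f^k_v(\mu)$. So only $a=1$ contributes, and $|\mu|=|\nu|+j$.

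We may assume that $\mu$ is a partition. The first factor is then a product of additive characters of the entries $u_{i,i+1}$, evaluated through $\varpi^{\nu_i}u_{i,i+1}\varpi^{-\mu_{i+1}}$. Its sum over $u$ is positive if $\nu_i\geq\mu_{i+1}$ for all $i$, and zero otherwise.

(3) Apply (2) with $\nu=(\mu_2,\mu_3,\dots)$ and $j=\mu_1$. Every index $\mu'$ in the sum has $|\mu'|=|\mu|$ and $\mu_i'\leq\mu_i$ for $i\geq2$. So either $\mu'=\mu$ or $\mu'_1>\mu_1$, and only $\mu$ contributes.
\end{proof}

\begin{proposition}\label{step}
Let $\pi$ be irreducible and purely ramified, with $m\geq1$. Assume that for every irreducible subquotient $\sigma$ of a derivative of $\pi$ and every $\mu\subseteq\lambda'$,
\begin{equation}\label{H}
\sigma(M_\mu)\neq0\ \Longrightarrow\ \mu=\lambda'\text{ and }c(\sigma)=|\lambda'|.
\end{equation}
Assume also that $\pi^{(k)}(M')\neq0$ for some $k$, and put $a=c(\pi)-|\lambda'|$. Then $(a,\lambda')$ is a partition. For $i\geq0$, the map $v\mapsto(f^k_v)_k$ identifies $\pi^{J_{a+i}}$ with the space of families of functions
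\[f^k:\{\text{partitions with at most $k-1$ parts, all $\leq i$}\}\longrightarrow\pi^{(k)}(M'),\qquad1\leq k\leq m.\]
\end{proposition}

\begin{proof}
We first check the hypotheses of Lemma \ref{recursion}. The first one follows from \eqref{H}. For the second, consider a Bernstein component which contributes to $\pi^{(k)}(M')$. By \eqref{H}, $c=|\lambda'|$ on this component. By Lemma \ref{level}, $T_j$ with $j>0$ kills $\sigma(M')$ for every irreducible $\sigma$ in it. An element of the Hecke algebra which kills all irreducible representations is zero \cite[2.20]{BZ76}. So $T_j=0$ on the whole component.

Let $0\neq v\in\pi^{J_\infty}$. Since $Q_\pi=1$, the series $Z(v)$ is a polynomial, by Lemma \ref{level}. We claim that
\begin{equation}\label{degree}
\deg Z(v)=\max\{\mu_1:f^k_v(\mu)\neq0\text{ for some }k\}.
\end{equation}
The inequality $\geq$ follows from Lemma \ref{recursion}(3). The inequality $\leq$ follows from Lemma \ref{recursion}(2), where $j\leq\mu_1$ in every term, because a vector of $\pi^{J_\infty}$ is determined by its functions $f^k$.

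In particular, all the $f^k_v$ have finite support. By \eqref{bz} and Lemma \ref{recursion}(1), we can now prescribe $f^1_v,f^2_v,\dots$ in turn, correcting $v$ at the $k$-th stage by an element of $\pi_k^{J_\infty}$. So $v\mapsto(f^k_v)_k$ is a bijection from $\pi^{J_\infty}$ onto the families of finitely supported functions.

Put $c_0=\max(1,\lambda_1')$, and let $c\geq c_0$ be the least integer such that $J_c$ fixes $v$. We claim that
\begin{equation}\label{exact}
c=a+\deg Z(v).
\end{equation}
Lemma \ref{level} gives $c\geq a+\deg Z(v)$. Suppose that the inequality is strict. Put $C=\oo/\pp^c$ and $M=M'\oplus C$, and let $S_0$ be the socle of $C$. By the same lemma, $v$ is a sum of vectors fixed by the groups attached to the quotients $M/S$, with $S$ simple.

If $\mu\subsetneq\lambda'$, then $\pi(M_\mu\oplus C)\subseteq\pi(M_\mu\oplus\oo)=0$, by Lemma \ref{support} and \eqref{H}. Now let $S\neq S_0$. Then $C$ embeds in $M/S$. It is a direct summand, because $\pp^c$ kills $M$ and $\oo/\pp^c$ is self-injective. A complement is isomorphic to $M/(S+C)$, which is a proper quotient of $M'$. Hence $\pi(M/S)=0$.

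It follows that $v\in\pi^{J_{c-1}}$, and so $c=c_0$ by minimality. If $c=\lambda_1'$, then $M/S_0$ also has the form $M_\mu\oplus C$ with $\mu\subsetneq\lambda'$, and $v=0$. Otherwise $M'=0$ and $c=1$, so $v$ is fixed by $K_m$. This is impossible, since $\pi$ is purely ramified. This proves \eqref{exact}.

By assumption, there is a vector $v\neq0$ whose functions $f^k_v$ are supported on the empty partition. For this vector, \eqref{degree} and \eqref{exact} give $a\geq c_0$. The description of $\pi^{J_{a+i}}$ follows from the same two equations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ramified}]
We argue by induction on $m$, the case $m=0$ being trivial.

(1) Since $\pi^{K_m}=0$, we can write $\mu=(\mu_1,\mu')$ with $\mu_1>0$. Then $\pi(M_{\mu'}\oplus\oo)\neq0$. By Lemma \ref{support}, there are an irreducible subquotient $\sigma$ of a derivative and a partition $\mu''\subseteq\mu'$ with $\sigma(M_{\mu''})\neq0$. By induction, $\sigma$ has a profile $b\preceq\mu''\preceq\mu'$. Then $(c(\pi)-|b|,b)$ is a profile of $\pi$. It is $\preceq\mu$, because $c(\pi)\leq|\mu|$ by Lemma \ref{level}.

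(2) Write $\lambda=(\lambda_1,\lambda')$, and let $\sigma$ run over the irreducible subquotients of the derivatives of $\pi$. If $b\preceq\lambda'$ is a profile of $\sigma$, then $(c(\pi)-|b|,b)\preceq\lambda$ is a profile of $\pi$, and hence $b=\lambda'$. So $\lambda'$ is minimal for every $\sigma$ of which it is a profile. There is at least one such $\sigma$, so $\lambda'$ is a partition by induction. It has fewer than $m$ parts.

If $\sigma(M_\mu)\neq0$ with $\mu\subseteq\lambda'$, then $\sigma$ has a profile $b\preceq\mu\preceq\lambda'$ by (1). Therefore $b=\mu=\lambda'$ and $c(\sigma)=|\lambda'|$. This proves \eqref{H}. Together with the induction hypothesis, it also gives $\dim\sigma(M_{\lambda'})=w_{\lambda'}(\sigma)$ for every $\sigma$. Proposition \ref{step} with $i=0$ now shows that $\lambda$ is a partition, and that
\[\dim\pi(M_\lambda)=\sum_k\dim\pi^{(k)}(M_{\lambda'})=\sum_kw_{\lambda'}(\pi^{(k)})=w_\lambda(\pi).\qedhere\]
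\end{proof}

\begin{corollary}\label{ramgen}
Theorem \ref{thmA} holds for purely ramified $\pi$.
\end{corollary}

\begin{proof}
Take $M'=0$, so that $J_c=K(c)$. The derivative $\pi^{(k)}$ has no $K_{m-k}$-fixed vector unless $k=m$, so \eqref{H} holds. Apply Lemma \ref{level} and Proposition \ref{step}. There are $\binom{i+m-1}{m-1}$ partitions with at most $m-1$ parts, all at most $i$, and the value of $f^m_v$ at the empty partition is the image of $v$ in $\pi_{U,\theta}$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Iwahori-spherical representations}
Let $F'$ be a local field of characteristic zero whose residue field has $q$ elements. The Iwahori--Hecke algebras of $G_m$ and $\GL_m(F')$ are isomorphic. This gives a bijection $\pi\mapsto\pi'$ between their irreducible Iwahori-spherical representations. It extends to an isomorphism of Grothendieck rings, and it matches unramified characters, twisted Steinberg representations and Langlands data (see \cite{Bor76} and \cite[\S4]{Sec09}).

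\begin{lemma}\label{transfer}
For irreducible Iwahori-spherical $\pi$, we have $c(\pi)=c(\pi')$ and $\dim\pi_{U,\theta}=\dim\pi'_{U,\theta}$. Moreover, $\dim\pi^{K(\lambda)}=\dim\pi'^{K(\lambda)}$ for all $\lambda$.
\end{lemma}

\begin{proof}
If the Langlands data consist of $n$ twisted Steinberg representations, then $f(\pi)=md-n$ and $f(\pi')=m-n$. This gives the first equality. The other quantities are additive. By Zelevinsky's classification \cite{Zel80}, it is enough to compare them on products of unramified characters of groups $G_{m_i}$. For such a product, the twisted Jacquet module has dimension $1$ if all $m_i=1$, and $0$ otherwise. By \eqref{mackey}, the dimension of the $K(\lambda)$-invariants is the number of filtrations of $M_\lambda$ whose $i$-th graded piece has at most $m_i$ generators. This number depends only on $q$, by \S\ref{modules}.
\end{proof}

\subsection{Generic representations}\label{generic}
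Let $\pi=\pi_r\times\pi_u$ be generic, so that both factors are generic. By Lemma \ref{transfer} and \cite[Theorem 9.7]{Zel80}, the twisted Jacquet module of $\pi_u$ is one-dimensional, and
\[\pi_u=\St(\Delta_1)\times\dots\times\St(\Delta_n).\]
Here the $\Delta_i$ are pairwise unlinked segments of unramified characters of $D^\times$, with step $|\cdot|$. The next lemma follows the method of Zelevinsky's proof of homogeneity \cite{Zel80}.

\begin{lemma}\label{kirillov}
If $v\in\pi^{P\cap K_m}$ and $W^m_v=0$, then $v=0$.
\end{lemma}

\begin{proof}
Suppose that $v\neq0$, and let $\tau$ be the $P$-span of $v$. The space $\tau^{(k)}\subseteq\pi^{(k)}$ is spanned by the values of $W^k_v$. Let $k$ be maximal with $\tau^{(k)}\neq0$. Then $k<m$, and $I_k(\tau^{(k)})\subseteq\tau$ by \eqref{bz}. Lemma \ref{support}, with $M'=0$, shows that $\tau^{(k)}$ has a non-zero $K_{m-k}$-fixed vector. So it has an irreducible Iwahori-spherical subrepresentation $\sigma$, and $I_k(\sigma)\subseteq\pi$.

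The modulus characters of $R_k$ and $P$ restrict to $|\cdot|^k$ and $|\cdot|$ on $G_{m-k}$. Hence the smooth dual of $I_k(\sigma)$ is smoothly induced from $\sigma^\vee|\cdot|^{k-1}\otimes\theta^{-1}$ \cite[2.25]{BZ76}. Restriction of linear forms gives a non-zero $P$-map from $\pi^\vee$ to this dual. By Frobenius reciprocity, $\sigma^\vee|\cdot|^{k-1}$ is a quotient of the $k$-th derivative of $\pi^\vee$, formed with $\theta^{-1}$.

Put $\sigma_0=\sigma|\cdot|^{-k/2}$. We have shown that $\sigma_0$ is the first factor of a subquotient of the normalised $(m-k,k)$ Jacquet module of $\pi$, and that $(\sigma_0|\cdot|)^\vee$ is the first factor of such a subquotient for $\pi^\vee$. By the geometric lemma, the cuspidal support of $\sigma_0$ is a sum of final subsegments of the $\Delta_i$, and that of $\sigma_0|\cdot|$ is a sum of initial subsegments.

Choose a line $\chi|\cdot|^{\mathbb Z}$ which meets these supports, and write the segments on it as intervals $[a_i,b_i]$. We obtain an equality of non-empty multisets
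\[\sum_i[x_i+1,b_i+1]=\sum_i[a_i,y_i],\qquad x_i\geq a_i,\quad y_i\leq b_i,\]
in which some intervals may be empty. Let $e$ be the least element. It lies in a non-empty interval $[x_i+1,b_i+1]$, so $a_i<e$. The element $b_i+1$ lies in a non-empty interval $[a_j,y_j]$. Therefore
\[a_i<e\leq a_j\leq b_i+1\leq b_j.\]
This says that $\Delta_i$ and $\Delta_j$ are linked, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $H_\pi(t)=\sum_{c\geq0}\dim\pi^{K(c)}\,t^c$. The submodules of $\oo/\pp^c$ form a chain, so $H_\pi=H_{\pi_r}H_{\pi_u}$ by \eqref{mackey}. The dimension assertions of the theorem amount to
\[H_\pi(t)=\dim\pi_{U,\theta}\cdot\frac{t^{c(\pi)}}{(1-t)^m}.\]
This formula holds for $\pi_r$ by Corollary \ref{ramgen}. It holds for $\pi_u'$ by \cite{JPSS81,Ree91}, and hence for $\pi_u$ by Lemma \ref{transfer}. Both sides are multiplicative, so it holds for $\pi$.

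The natural map is $D^\times$-equivariant, and its source and target have the same dimension. It remains to prove that it is injective. Let $v\in\pi^{K(c(\pi))}$. Take $M'=0$, and form $Z(v)$ in $\pi^{J_\infty}$. If $c(\pi)\geq1$, then $Z(v)=Q_\pi^{-1}v$ by Lemma \ref{level}.

If $c(\pi)=0$, that lemma gives the same formula for the series formed with all lattices. The lattices on which $\phi_\infty$ is not surjective are those contained in $\eta\oo^m$, where $\eta=\diag(1,\dots,1,\varpi)$. So $Z(v)=Q_\pi^{-1}(v-z\pi(\eta)v)$. The matrix $\varpi1_m$ preserves the line $\pi^{K_m}$, so $\pi(\eta)v$ is a multiple of $\pi(t_{(-1,\dots,-1)})v$.

In both cases, $f^m_{T_jv}(\nu)$ is a linear combination of values of $f^m_v$ at partitions of size at most $|\nu|$. Now suppose that $v$ maps to zero in $\pi_{U,\theta}$, so that $f^m_v$ vanishes at the empty partition. If $f^m_v\neq0$, choose $\mu$ of least size in its support, with $\mu_1$ maximal. Then $\nu=(\mu_2,\mu_3,\dots)$ has smaller size, so $f^m_{T_{\mu_1}v}(\nu)=0$. This contradicts Lemma \ref{recursion}(3). Hence $W^m_v=0$, and $v=0$ by Lemma \ref{kirillov}.
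\end{proof}

\subsection{Arbitrary irreducible representations}
Let $\pi'$ be an irreducible representation of $\GL_m(F')$. Atobe, Kondo and Yasuda \cite[Theorem 2.1]{AKY22} prove that $\pi'^{K(\lambda(\pi'))}$ is one-dimensional, and that the parts of $\lambda(\pi')$ are the successive drops of the conductor along the iterated highest derivatives of $\pi'$. In particular $|\lambda(\pi')|=c(\pi')$. The following is the precise form of Theorem \ref{thmB}.

\begin{theorem}\label{general}
Let $\pi=\pi_r\times\pi_u$ be irreducible, and let $a$ be the smallest profile of $\pi_r$ for the order $<$. Then $\pi^{K(\mu)}=0$ for $|\mu|<c(\pi)$, and
\[\lambda(\pi)=a+\lambda(\pi_u'),\qquad|\lambda(\pi)|=c(\pi),\qquad\dim\pi^{K(\lambda(\pi))}=w_a(\pi_r).\]
\end{theorem}

\begin{proof}
The vanishing is part of Lemma \ref{level}. The profile $a$ is minimal for $\preceq$. So Theorem \ref{ramified} gives $\lambda(\pi_r)=a$ and $\dim\pi_r(M_a)=w_a(\pi_r)$. Put $b=\lambda(\pi'_u)$. By Lemma \ref{transfer}, $\lambda(\pi_u)=b$ and $\dim\pi_u(M_b)=1$. By \eqref{mackey},
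\[\dim\pi(M_\lambda)=\sum_{\mu\geq a,\ \nu\geq b}g^\lambda_{\mu\nu}\,\dim\pi_r(M_\mu)\,\dim\pi_u(M_\nu).\]
By \eqref{hall}, a non-zero term has $\lambda\geq\mu+\nu\geq a+b$. For $\lambda=a+b$, the only such term has $\mu=a$ and $\nu=b$, and it equals $w_a(\pi_r)$. Finally, $|a|+|b|=c(\pi_r)+c(\pi_u)=c(\pi)$.
\end{proof}

\begin{remark}
By Lemma \ref{level}, every $v\in\pi^{K(\lambda(\pi))}$ satisfies $Z(v)=Q_\pi^{-1}v$. So all newforms are eigenvectors of the operators $T_j$, and they are test vectors for the Godement--Jacquet $L$-factor. For generic representations of $\GL_m(F)$ this is due to \cite{KY12,Hum21}.
\end{remark}

\section{Further results on Speh representations}

Let $\rho$ be a cuspidal representation of $G_r$, other than an unramified character of $D^\times$. Its Jacquet--Langlands transfer is attached to a segment of some length $s$, built on a cuspidal representation $\sigma$ of $\GL_n(F)$. The integer $s$ divides $d$ (see \cite{Tad90,Bad07}). Put $h=d/s$, so that $n=rh$. Let $\Sp(\rho,k)$ be the Speh representation attached to a segment of length $k$ built on $\rho$. Put $p_k=\dim\Sp(\rho,k)_{U,\theta}$ and $p_0=1$.

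\begin{corollary}\label{speh}
Write $k=ah+b$ with $0\leq b<h$. Then
\[\lambda(\Sp(\rho,k))=\bigl(\underbrace{hc(\rho),\dots,hc(\rho)}_{a},\,bc(\rho)\bigr),\]
and the space of newforms has dimension $p_b$. In particular, it is a line when $h$ divides $k$.
\end{corollary}

\begin{proof}
We recall the comparison of germs used in \cite{Cai23,NS23}. The extended Jacquet--Langlands correspondence sends $\Sp(\sigma,js)$ to $\pm\Sp(\rho,j)$ \cite{Bad07}. By \cite{Pra00} and \cite[Theorems 1.6, 1.7]{HV23}, $p_j$ is, up to sign, the coefficient of the orbit of Jordan type $((rj)^d)$ in the germ expansion of $\Sp(\sigma,js)$. This expansion has a unique maximal orbit, of type $(n^{js})$, with coefficient $1$ (see \cite[II.2]{MW87} and \cite[Theorem 1.6]{HV23}). Hence $p_h=1$, and $p_j=0$ for $j>h$. For $0<j<h$, the representation $\Sp(\rho,h)$ embeds in a product of twists of $\Sp(\rho,j)$ and $\Sp(\rho,h-j)$. So $p_j>0$.

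By the formula for the Jacquet modules of a Speh representation \cite{Tad90,MS14}, the derivative of $\Sp(\rho,k)$ of order $rj$ consists of $p_j$ copies of an unramified twist of $\Sp(\rho,k-j)$, and the other derivatives vanish. The profiles are therefore the sequences $(k_1c(\rho),k_2c(\rho),\dots)$ with $\sum k_i=k$ and $1\leq k_i\leq h$. For such a profile, $w=\prod p_{k_i}$. The smallest one comes from $(h,\dots,h,b)$, and Theorem \ref{general} applies.
\end{proof}

\begin{remark}
Let $\tau$ be an irreducible representation of $D^\times$ of dimension $e>1$, and let $\Sp(\tau)$ be the Speh representation of $\GL_2(D)$, normalised as in \cite{NS23}. By Theorem \ref{thmA}, its newforms have level $2c(\tau)$, and the results of \cite{NS23} describe them as a representation of $D^\times$. If $D$ is quaternionic, they form a line on which $D^\times$ acts by the central character of $\tau$ composed with the reduced norm. If $D$ is arbitrary and $\tau$ has depth zero, they have dimension $e(e-1)/2$, and for odd $e$ they afford $\bigwedge^2\tau$.
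\end{remark}

\begin{thebibliography}{ABPS16}

\bibitem[ABPS16]{ABPS16}
A.-M. Aubert, P. Baum, R. Plymen and M. Solleveld, \emph{The local Langlands correspondence for inner forms of $\mathrm{SL}_n$}, Res. Math. Sci. \textbf{3} (2016), Paper No. 32.

\bibitem[AKY22]{AKY22}
H. Atobe, S. Kondo and S. Yasuda, \emph{Local newforms for the general linear groups over a non-archimedean local field}, Forum Math. Pi \textbf{10} (2022), e24.

\bibitem[Bad07]{Bad07}
A. I. Badulescu, \emph{Jacquet--Langlands et unitarisabilit\'e}, J. Inst. Math. Jussieu \textbf{6} (2007), 349--379.

\bibitem[Bor76]{Bor76}
A. Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. \textbf{35} (1976), 233--259.

\bibitem[BZ76]{BZ76}
I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a local non-Archimedean field}, Uspehi Mat. Nauk \textbf{31} (1976), no.~3, 5--70.

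\bibitem[BZ77]{BZ77}
I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 441--472.

\bibitem[Cai23]{Cai23}
Y. Cai, \emph{Quaternionic Speh representations}, Doc. Math. \textbf{28} (2023), 903--937.

\bibitem[Cas73]{Cas73}
W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. \textbf{201} (1973), 301--314.

\bibitem[GJ72]{GJ72}
R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math., vol. 260, Springer, 1972.

\bibitem[Hum21]{Hum21}
P. Humphries, \emph{Test vectors for nonarchimedean Godement--Jacquet zeta integrals}, Bull. Lond. Math. Soc. \textbf{53} (2021), 92--99.

\bibitem[HV23]{HV23}
G. Henniart and M.-F. Vign\'eras, \emph{Representations of $\GL_n(D)$ near the identity}, arXiv:2305.06581.

\bibitem[Jac12]{Jac12}
H. Jacquet, \emph{A correction to Conducteur des repr\'esentations du groupe lin\'eaire}, Pacific J. Math. \textbf{260} (2012), 515--525.

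\bibitem[JPSS81]{JPSS81}
H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.

\bibitem[KY12]{KY12}
S. Kondo and S. Yasuda, \emph{Local $L$ and epsilon factors in Hecke eigenvalues}, J. Number Theory \textbf{132} (2012), 1910--1948.

\bibitem[Mac95]{Mac95}
I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mat13]{Mat13}
N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. \textbf{18} (2013), 1191--1214.

\bibitem[MS14]{MS14}
A. M\'inguez and V. S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$}, Duke Math. J. \textbf{163} (2014), 795--887.

\bibitem[MW87]{MW87}
C. M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987), 427--452.

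\bibitem[NS23]{NS23}
S. Nadimpalli and M. Sheth, \emph{Twisted Jacquet modules: a conjecture of D. Prasad}, arXiv:2310.00735.

\bibitem[PR00]{PR00}
D. Prasad and A. Raghuram, \emph{Kirillov theory for $\GL_2(D)$ where $D$ is a division algebra over a non-Archimedean local field}, Duke Math. J. \textbf{104} (2000), 19--44.

\bibitem[Pra00]{Pra00}
D. Prasad, \emph{Comparison of germ expansion on inner forms of $\GL(n)$}, Manuscripta Math. \textbf{102} (2000), 263--268.

\bibitem[Ree91]{Ree91}
M. Reeder, \emph{Old forms on $\GL_n$}, Amer. J. Math. \textbf{113} (1991), 911--930.

\bibitem[S\'ec09]{Sec09}
V. S\'echerre, \emph{Proof of the Tadi\'c conjecture (U0) on the unitary dual of $\GL_m(D)$}, J. Reine Angew. Math. \textbf{626} (2009), 187--203.

\bibitem[Shi76]{Shi76}
T. Shintani, \emph{On an explicit formula for class-$1$ ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976), 180--182.

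\bibitem[Tad90]{Tad90}
M. Tadi\'c, \emph{Induced representations of $\GL(n,A)$ for $p$-adic division algebras $A$}, J. Reine Angew. Math. \textbf{405} (1990), 48--77.

\bibitem[Zel80]{Zel80}
A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. II. On irreducible representations of $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 165--210.

\end{thebibliography}
\end{document}
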